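\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{pr}{Proposition}
\newtheorem{tm}{Theorem}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Cotor}{\operatorname{Cotor}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\bpf}{\noindent {\em Proof.} }
\newcommand{\epf}{\qed \vspace{+10pt}}

\begin{document}
\title{Hodge integrals and the Hodge--Riemann relations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\pagestyle{plain}
\setcounter{section}{-1}
\section{\bf Introduction}
\subsection{}

Let $g\geq 2$, let $n\in\{0,1\}$, and let $D=g-2+n$. Chow groups,
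homology and cohomology have $\Q$-coefficients unless otherwise
stated. Let $\E$ be the Hodge bundle on $\Mb_{g,n}$, with Chern
classes $\lambda_i$.

In [P], the degenerate contributions of a curve to the
Gromov--Witten invariants of a 3-fold are reduced to integrals over
$\Mb_{g,1}$ containing the factor $\lambda_g\lambda_{g-1}$. The
reduction is possible because this class restricts to zero on every
boundary divisor. For the same reason, there is a well-defined
evaluation
$$\langle x\rangle=\int_{\Mb_{g,n}}\overline{x}\,\lambda_g\lambda_{g-1},
\qquad x\in A^D(M_{g,n}),$$
where $\overline{x}$ is any extension of $x$.

The tautological ring $\cR^*(M_{g,n})\subset A^*(M_{g,n})$ is
generated by the classes $\kappa_i$ and, if $n=1$, by the cotangent
class $\psi$. Its {\em Gorenstein quotient} $\cG^*(M_{g,n})$ is the
quotient by the kernel of the pairing $\langle xy\rangle$. Thus
$\cG^*(M_{g,n})$ is the ring defined by the
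$\lambda_g\lambda_{g-1}$ integrals. The signs of this pairing, and
its extension to non-tautological classes, are determined here.

\subsection{Faber's conjectures}
The ring $\cR^*(M_g)$ vanishes above degree $g-2$ and is
1-dimensional in that degree [L], [F]. Faber conjectured that it has
the formal properties of the algebraic cohomology of a projective
manifold of dimension $g-2$. Conjecture 1(a) of [F] says the pairing
is perfect. Conjecture 1(bis) says the Hard Lefschetz and Hodge
positivity properties hold for $\kappa_1$.

Pixton has recently shown that the pairing is not perfect for $g=25$
[Pi]. Hard Lefschetz and Hodge positivity together imply perfectness,
so the Gorenstein quotient is the only quotient of $\cR^*(M_g)$ with
socle in degree $g-2$ on which they can hold. They do hold there, in
every genus.

\begin{tm}
Let $0\leq 2k\leq D$.
\begin{enumerate}
\item[(i)] Multiplication by $\kappa_1^{D-2k}$ is an isomorphism
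$$\cG^k(M_{g,n})\to\cG^{D-k}(M_{g,n}).$$
\item[(ii)] If $x\in\cG^k(M_{g,n})$ is nonzero and
$\kappa_1^{D-2k+1}x=0$, then
$$(-1)^k\,\langle \kappa_1^{D-2k}x^2\rangle>0.$$
\end{enumerate}
\end{tm}

\noindent Theorem 1 is the main result of the paper. It shows that
the ranks $r_k=\dim\cG^k(M_g)$ of Faber's intersection matrices are
nondecreasing up to the middle degree. It also shows that the form
$\langle\kappa_1^{g-2-2k}xy\rangle$ on $\kappa$ polynomials of
degree $k$ has signature
$$\sum_{i=0}^k(-1)^i(r_i-r_{i-1}).$$
The inequalities can be close. In genus 6,
$$\langle\kappa_1^4\rangle:\langle\kappa_1^2\kappa_2\rangle:
\langle\kappa_2^2\rangle=1:\frac{127}{2304}:\frac{113}{36864},$$
and (ii) for $k=2$ amounts to $16272>16129$.

The kernel of $\cR^*(M_g)\to\cG^*(M_g)$ is not determined here. In
particular, we do not prove that it vanishes up to the middle degree,
nor that the Faber--Zagier relations [PP] are complete.

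\subsection{Non-tautological classes}
There are algebraic cycles on $\Mb_g$, and even on $M_g$, whose
cohomology classes are not tautological [GP], [vZ]. All of them
become tautological after multiplication by
$\lambda_g\lambda_{g-1}$.

\begin{tm}
For every $x\in H^{2k}(\Mb_{g,n})$, there is a polynomial $P$ in the
$\kappa$ and $\psi$ classes for which
$$\lambda_g\lambda_{g-1}\,x=\lambda_g\lambda_{g-1}\,P
\ \in H^*(\Mb_{g,n}).$$
The assignment $x\mapsto P$ defines an isomorphism of rings
$$H^{2*}(\Mb_{g,n})/\Ann(\lambda_g\lambda_{g-1})
\ \cong\ \cG^*(M_{g,n}).$$
In particular, the quotient map $\cR^*(M_{g,n})\to\cG^*(M_{g,n})$
extends canonically to a ring homomorphism
$A^*(M_{g,n})\to\cG^*(M_{g,n})$.
\end{tm}

\noindent The last map is the analogue for curves of the tautological
projection on the moduli space of abelian varieties [CMOP], whose
multiplicativity is the homomorphism conjecture of [C+]. Theorem 2
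also shows that every relation predicted by Conjecture 1(a) holds in
$H^*(\Mb_g)$ after multiplication by $\lambda_g\lambda_{g-1}$. This
includes the genus 25 relation which fails on $M_{25}$.

\subsection{Method}
The quotient of $H^{2*}(\Mb_{g,n})$ by
$\Ann(\lambda_g\lambda_{g-1})$ is first shown to satisfy Hard
Lefschetz and the Hodge--Riemann relations. The argument uses the
nefness of $\E$ and the descent theorem of Cattani--Kaplan--Schmid
and Kashiwara--Kawai [CKS], [KK], in the form given by
Amini--Huh--Larson [AHL]. The use of projective bundles for such
questions goes back to Bloch--Gieseker [BG]; see also [RT].

The Hodge--Riemann relations do not pass to subrings, so the whole
quotient must be proven tautological. By Hard Lefschetz, it is enough
to do so in cohomological degrees at most $D$. The theorems of Harer
and Madsen--Weiss [H], [MW] reach only to about $2g/3$. The following
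result closes the gap.

\begin{tm}
Let $k\leq g-1$ be even. Every class in $H^k(\Mb_{g,n})$ restricts on
$M_{g,n}$ to a polynomial in the $\kappa$ and $\psi$ classes.
\end{tm}

Let $\Gamma_{g,b}$ be the mapping class group of a genus $g$ surface
with $b$ boundary circles. Boundary connected sum makes
$\bigoplus_g H_*(\Gamma_{g,1})$ a graded commutative algebra. Let
$\sigma\in H_0(\Gamma_{1,1})$ be the point class. The group
$H_2(\Gamma_{3,1})$ is 1-dimensional and is detected by $\lambda_1$
(see [GKR]). Let $\nu$ be a generator. Theorem 3 is obtained by
combining an operation which attaches moving elliptic tails with the
next statement.

\begin{tm}
For $g\geq 4$, multiplication by $\nu$,
$$H_{d-2}(\Gamma_{g-3,1},\Gamma_{g-4,1})\to
H_d(\Gamma_{g,1},\Gamma_{g-1,1}),$$
is surjective for $d\leq g-1$ and bijective for $d\leq g-2$.
\end{tm}

\noindent This secondary stability was discovered by
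Galatius--Kupers--Randal-Williams, who proved it in a range of slope
$4/5$ [GKR]. Slope 1 is needed here. It is reached by computing
Randal-Williams' stability Hopf algebra [RW] with Harer's complexes
of arcs and curves. A range of slope 1 also appears in Gaifullin's
work on Torelli groups [Ga], which is not used.

Sections 1 and 2 assume Theorem 3, and Section 3 assumes Theorem 4.
Section 4 is independent of the others.

\section{\bf Theorem 1}
\subsection{Lefschetz modules}
Let $A$ be a finite dimensional commutative graded $\R$-algebra, and
let $K\subset A^1$ be a nonempty open convex cone. Let $M$ be a
finite dimensional graded $A$-module with an $A$-invariant symmetric
form $Q$. Following [AHL], $M$ is a {\em Lefschetz module of degree
$d$} for $K$ if the following hold:
\begin{enumerate}
\item[(a)] $Q$ pairs $M^i$ and $M^j$ perfectly if $i+j=d$, and
trivially otherwise.
\item[(b)] For $L\in K$ and $2k\leq d$, the map
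$L^{d-2k}:M^k\to M^{d-k}$ is bijective.
\item[(c)] For such $L$ and $k$, the form $(-1)^kQ(x,L^{d-2k}y)$ is
positive definite on the kernel of $L^{d-2k+1}$ in $M^k$.
\end{enumerate}

\vspace{5pt}
\noindent{\bf Descent theorem} ([AHL, Corollary 1.11], case $k=0$).
{\em If $t$ lies in the closure of $K$, then
$\ker t/(\ker t\cap\im t)$, with the induced form, is a Lefschetz
module of degree $d$ for $K+\R t$.}
\vspace{5pt}

We apply the theorem to modules of the following shape. Let $N$ be a
graded module with an invariant form $Q$ over a subalgebra of $A$
containing classes $c_i$ of degree $i$. Let
$$f(t)=t^r-c_1t^{r-1}+\cdots+(-1)^rc_r,\qquad M=N[t]/(tf(t)).$$
For $x\in M$ and $y\in N$, the pairing of $x$ with $yt^j$ is defined
to be $Q(z,y)$, where $z$ is the coefficient of $t^r$ in the
representative of $t^jx$ of degree at most $r$.

\begin{pr}
Suppose $M$ is a Lefschetz module of degree $d$ for $K$, and $t$ lies
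in the closure of $K$. Then $N/\Ann(c_r)$, with the form
$Q(x,c_ry)$, is a Lefschetz module of degree $d-2r$ for $K+\R t$.
\end{pr}

\bpf
The kernel of $t$ is $N\cdot f(t)$. The image of $t$ consists of the
elements with constant term zero. Hence $x\mapsto xf(t)$ identifies
$N/\Ann(c_r)$ with $\ker t/(\ker t\cap\im t)$ and raises degrees by
$r$. Since $f(t)^2=(-1)^rc_rf(t)$, the pairing of $xf(t)$ and $yf(t)$
is $(-1)^rQ(x,c_ry)$. In (c), this sign cancels the sign of the
degree shift.
\epf

\subsection{The class $\lambda_g\lambda_{g-1}$}
Let $Y$ be a nonsingular proper Deligne--Mumford stack with
projective coarse space. Let $C$ be the Weil operator, acting by
$i^{p-q}$ on $H^{p,q}(Y)$. By Hodge theory, $H^{2*}(Y,\R)$ with the
form $\int_Y x\cdot Cy$ is a Lefschetz module of degree $\dim Y$ for
the ample cone. We take $A$ to be the algebra generated by the real
divisor classes and any further algebraic classes required.

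Let $V=H^{2*}(\Mb_{g,n},\R)$ and
$Z=V/\Ann(\lambda_g\lambda_{g-1})$.

\begin{pr}
With the form $\int\lambda_g\lambda_{g-1}\,x\cdot Cy$, the algebra
$Z$ satisfies (a), (b), and (c) for $d=D$ and $L=\kappa_1$.
\end{pr}

\bpf
Consider the fiber product of bundles of rank 1 quotients
$$Y=\mathbf{P}(\E\oplus\mathcal{O})\times_{\Mb_{g,n}}\mathbf{P}(\E),$$
of dimension $5g-4+n$, with hyperplane classes $\xi$ and $\zeta$. The
bundle $\E$ is nef [Kol] and $\kappa_1$ is ample [Co]. So $\xi$ and
$\zeta$ lie in the closure of the ample cone $K$ of $Y$, and
$\xi+\zeta+\kappa_1\in K$. Let
$f(t)=\sum_{i=0}^g(-1)^i\lambda_it^{g-i}$. Then
$$H^{2*}(Y,\R)=N[\xi]/(\xi f(\xi)),\qquad N=V[\zeta]/(f(\zeta)).$$
Since $N$ is free over $V$, Proposition 1 shows that
$$N/\Ann(\lambda_g)=V'[\zeta]/(f(\zeta)),\qquad
V'=V/\Ann(\lambda_g),$$
is a Lefschetz module of degree $3g-4+n$ for $K+\R\xi$. The form on
$V'$ is $\int\lambda_g\,x\cdot Cy$.

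Mumford's relation gives $\lambda_g^2=0$, so $\lambda_g$ acts by zero
on $V'$. Over $V'$, therefore,
$$f(\zeta)=\zeta\cdot\big(\zeta^{g-1}-\lambda_1\zeta^{g-2}+\cdots
+(-1)^{g-1}\lambda_{g-1}\big).$$
Proposition 1 applies again, with $t=\zeta$ and $r=g-1$. We find that
$Z=V'/\Ann(\lambda_{g-1})$ is a Lefschetz module of degree $D$ for
the cone $K+\R\xi+\R\zeta$. This cone contains $\kappa_1$.
\epf

\begin{pr}
The algebra $Z$ is generated by the $\kappa$ and $\psi$ classes, and
equals $\cG^*(M_{g,n})\otimes\R$.
\end{pr}

\bpf
Let $x\in H^{2k}(\Mb_{g,n})$ with $2k\leq D$. Since $D\leq g-1$,
Theorem 3 gives a polynomial $P$ for which $x-P$ vanishes on
$M_{g,n}$. By [D], $x-P$ is pushed forward from the normalization of
the boundary. It is therefore killed by $\lambda_g\lambda_{g-1}$.
Hence $Z^k$ is spanned by monomials in $\kappa$ and $\psi$ for
$2k\leq D$. By (b), the same is true for all $k$.

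By (a), a polynomial vanishes in $Z$ exactly when it pairs to zero
with all of $Z$, that is, with all polynomials. This is the condition
for vanishing in $\cG^*(M_{g,n})$.
\epf

The operator $C$ fixes the $\kappa$ and $\psi$ classes. Theorem 1
follows from Propositions 2 and 3.

\section{\bf Theorem 2}
The formation of $\Ann(\lambda_g\lambda_{g-1})$ commutes with
extension of scalars from $\Q$ to $\R$. So the first two assertions
of Theorem 2 follow from Proposition 3. Composition with the cycle
class map gives a ring homomorphism
$$A^*(\Mb_{g,n})\to\cG^*(M_{g,n}).$$
Cycles supported on the boundary are killed by
$\lambda_g\lambda_{g-1}$ and map to zero. By excision, the
homomorphism factors through $A^*(M_{g,n})$. On $\kappa$ and $\psi$
polynomials it is the quotient map.

\section{\bf Theorem 3}
\subsection{Elliptic tails}
Let $M^c_{g,m}$ be the moduli space of curves of compact type. Define
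$$B=\bigoplus_{g\geq1}H_*(M^c_{g,1}),\qquad
\overline{B}=\bigoplus_{g\geq1}H_*(\Mb_{g,1}).$$
Two 1-pointed curves may be attached to a rational curve which
carries the new marking. This operation makes $B$ and $\overline{B}$
associative, graded commutative algebras. Pinching the two curves of
a boundary connected sum shows that the natural maps
$$\bigoplus_{g\geq1}H_*(\Gamma_{g,1})\to B\to\overline{B}$$
are multiplicative. We keep the notation $\sigma$ and $\nu$ for the
images of these classes.

Let $\mathcal{J}\to M^c_{g,1}$ be the universal Jacobian. Let
$\theta\in H^2(\mathcal{J})$ be the polarization class, normalized so
that multiplication by an integer $q$ acts on $\theta$ by $q^2$. The
eigenvalues of this action on $H^*(\mathcal{J})$ are $q^i$ with
$i\leq2g$. Hence
\begin{equation}\label{theta}
\theta^m=0\quad\text{for } m>g.
\end{equation}

Label the markings of $M^c_{g,1+2m}$ by $p_0,\ldots,p_{2m}$. Let
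$a_i$ be the Abel--Jacobi map to $\mathcal{J}$ given by $p_i-p_0$,
twisted to have degree 0 on each component. Let
$$\theta_{ij}=(a_i+a_j)^*\theta-a_i^*\theta-a_j^*\theta.$$
There are maps
$$M^c_{g,1}\ \stackrel{\pi}{\longleftarrow}\ M^c_{g,1+2m}\
\stackrel{\gamma}{\longrightarrow}\ M^c_{g+2m,1},$$
where $\pi$ forgets $p_1,\ldots,p_{2m}$ and $\gamma$ attaches a fixed
elliptic curve at each of these points. As $\pi$ is proper and flat,
there is a pull-back $\pi^!$ on homology. For $b\in H_*(M^c_{g,1})$,
define
$$\Theta_m(b)=\gamma_*\big(\theta_{12}\theta_{34}\cdots
\theta_{2m-1,2m}\cap\pi^!b\big),\qquad
\Theta(b)=\sum_{m\geq0}\Theta_m(b)\frac{u^m}{m!}.$$
The constant term of $\Theta(b)$ is $b$.

\begin{pr}
If $b$ has genus $g$, then $\Theta(b)$ is a polynomial in $u$ of
degree at most $g$. Moreover, $\Theta(bb')=\Theta(b)\Theta(b')$.
\end{pr}

\bpf
Both $\pi$ and $\gamma$ are invariant under permutations of the $2m$
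points. So $\theta_{12}\cdots\theta_{2m-1,2m}$ may be replaced by its
average over all perfect matchings. Pull back $\theta^m$ by the sum
map $\mathcal{J}^{2m}\to\mathcal{J}$, and take the component of
weight 1 for multiplication in each factor. The result is a nonzero
multiple of this average. The first claim follows from
(\ref{theta}).

Consider a curve $C\cup\mathbf{P}^1\cup C'$ with
$p_0\in\mathbf{P}^1$. The $\pi$-preimage of the corresponding
boundary stratum has one component, of multiplicity 1, for each
distribution of the $2m$ points among $C$, $\mathbf{P}^1$, and $C'$.
This expresses $\pi^!(bb')$ as a sum over distributions. The Jacobian
is the product of the Jacobians of $C$ and $C'$, and $\theta$ is the
sum of their polarizations. If $p_i$ lies on $C$, then $a_i$ is the
Abel--Jacobi map of $C$ based at the node, and its second component
is zero. The same holds with $C$ and $C'$ exchanged. If $p_i$ lies on
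$\mathbf{P}^1$, then $a_i=0$.

Hence $\theta_{ij}$ restricts to the same class for $C$ if both
points lie on $C$, to the same class for $C'$ if both lie on $C'$,
and to zero otherwise. Only distributions of the $m$ pairs between
$C$ and $C'$ contribute, and
$$\Theta_m(bb')=\sum_{i=0}^m\binom{m}{i}\Theta_i(b)\Theta_{m-i}(b').$$
\epf

By Proposition 4, $\Theta(\sigma)=\sigma+u\eta$ for a class
$\eta\in H_2(M^c_{3,1})$.

\begin{pr}
In $\overline{B}$, the class $\nu$ lies in
$\Q\,\eta+\sigma\cdot H_2(\Mb_{2,1})$.
\end{pr}

\bpf
For $h>0$, let $\delta_h$ be the boundary divisor whose unmarked side
has genus $h$. By [AC], $H^2(\Mb_{3,1})$ has basis
$\lambda_1,\psi,\delta_0,\delta_1,\delta_2$. Also, $H^2(\Mb_{2,1})$
has basis $\lambda_1,\psi,\delta_1$, with
$\delta_0=10\lambda_1-2\delta_1$. Under the map
$\Mb_{2,1}\to\Mb_{3,1}$ defining multiplication by $\sigma$, the five
classes pull back to $\lambda_1,0,\delta_0,\delta_1,-\psi$. Hence
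$\sigma\cdot H_2(\Mb_{2,1})$ is the common kernel of $\psi$ and
$$w=10\lambda_1-\delta_0-2\delta_1.$$
The class $\nu$ comes from surfaces with boundary, so $\psi(\nu)=0$.
It remains to show $\psi(\eta)=0$ and $w(\eta)\neq0$.

The fiber of $M^c_{1,3}$ over an elliptic curve $E$ is the blow-up of
$E\times E$ at the origin. Let $e$ be the exceptional curve. Let
$F_1$, $F_2$, $F_{12}$ be the pull-backs of the divisors $p_1=0$,
$p_2=0$, $p_1=p_2$. The class $\theta_{12}$ is the pull-back of
$[p_1+p_2=0]$ minus $F_1+F_2$. It pairs to 0 with $e,F_1,F_2$ and to
2 with $F_{12}$. On this surface,
$$\psi_0=F_1+F_2-e,\qquad\psi_i=F_i+F_{12}-e\quad(i=1,2),$$
$$\gamma^*\lambda_1=\gamma^*\delta_0=0,\qquad
\gamma^*\delta_1=e-\psi_1-\psi_2.$$
Therefore $\psi(\eta)=0$ and $w(\eta)=8$.
\epf

\begin{pr}
If $y\in H_*(\Gamma_{g,1})$ is killed by a power of $\sigma$, then
the image of $y$ in $\overline{B}$ is killed by a power of $\nu$.
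\end{pr}

\bpf
Suppose $\sigma^ay=0$. By Proposition 4,
$$(\sigma+u\eta)^a\,\Theta(y)=0\ \in B[u].$$
If a polynomial is killed by $(\sigma+u\eta)^a$, its leading
coefficient is killed by $\eta^a$. Multiplication by $\eta^a$ then
gives a polynomial of lower degree with the same property. Hence
$\eta^{a(g+1)}\Theta(y)=0$, and so $\eta^{a(g+1)}y=0$. Both $\sigma$
and $\eta$ now act nilpotently on $y$. By Proposition 5, so does
$\nu$ in $\overline{B}$.
\epf

\subsection{Torsion classes}
By [MW], the stable cohomology of the groups $\Gamma_{g,1}$ is
$\Q[\kappa_1,\kappa_2,\ldots]$. In particular, the stable homology
vanishes in odd degrees.

\begin{pr}
Let $k\leq g-1$ be even. If $y\in H_k(\Gamma_{g,1})$ is killed by a
power of $\sigma$ and by a power of $\nu$, then $y=0$.
\end{pr}

\bpf
Let $\Gamma_\infty$ be the colimit of the groups $\Gamma_{h,1}$. On
chains, we stabilize on the right and multiply by a cycle
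representing $\nu$ on the left, so the two operations commute.
Consider
\begin{equation}\label{rel}
\nu:H_d(\Gamma_\infty,\Gamma_{h,1})\to
H_{d+2}(\Gamma_\infty,\Gamma_{h+3,1}).
\end{equation}
Filter the mapping cone by genus. The graded pieces are the cones of
the maps of Theorem 4 in genera at least $h+4$. So the cone has no
homology in degrees at most $h+3$, and (\ref{rel}) is injective for
$d\leq h$.

Since $y$ is stably trivial, $y=\partial z$ for some
$z\in H_{k+1}(\Gamma_\infty,\Gamma_{g,1})$. If $\nu^my=0$, then
$\nu^mz$ comes from $H_{k+1+2m}(\Gamma_\infty)=0$. As $k+1\leq g$,
each of the $m$ multiplications by $\nu$ is injective. Hence $z=0$.
\epf

\subsection{Weights}
Let $M^\circ_{g}\to M_{g,1}$ be the bundle of nonzero tangent vectors
at the marking. Its homology is $H_*(\Gamma_{g,1})$, which therefore
carries a mixed Hodge structure. The product is a morphism of mixed
Hodge structures, since it is induced by the inclusion of a punctured
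neighborhood of a boundary stratum (see [HL, Section 4]). The classes
$\sigma$ and $\nu$ have types $(0,0)$ and $(-1,-1)$.

The space $M^\circ_g$ is compactified by a $\mathbf{P}^1$-bundle over
$\Mb_{g,1}$. The cohomology of this bundle is generated over
$H^*(\Mb_{g,1})$ by the class of the zero section, which vanishes on
$M^\circ_g$. By [D], we conclude
\begin{equation}\label{wt}
W_{-k-1}H_k(\Gamma_{g,1})=
\ker\big(H_k(\Gamma_{g,1})\to H_k(\Mb_{g,1})\big).
\end{equation}

Let $k\leq g-1$ be even. Suppose $y\in H_k(\Gamma_{g,1})$ pairs to
zero with all $\kappa$ monomials. By [MW], $\sigma^ay=0$ for some
$a$. By Proposition 6 and (\ref{wt}), $\nu^my$ lies in $W_{-k-2m-1}$
for some $m$. Multiplication by $\nu^m$ is a morphism of mixed Hodge
structures between the kernels of $\sigma^a$, up to a Tate twist, and
so is strict for $W$. Hence there is a class $y'\in W_{-k-1}$ with
$$\sigma^ay'=0,\qquad\nu^my'=\nu^my.$$
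Proposition 7 gives $y=y'$. So $y$ maps to zero in $H_k(\Mb_{g,1})$.
Dually, every $x\in H^k(\Mb_{g,1})$ restricts on $M^\circ_g$ to a
$\kappa$ polynomial $P$.

By the Gysin sequence, $x-P=\psi x'$ on $M_{g,1}$. By strictness,
$x'$ may be chosen of weight $k-2$, and then $x'$ extends to
$\Mb_{g,1}$. Induction on $k$ proves Theorem 3 for $n=1$. The case
$n=0$ follows from the formula $(2g-2)x=\pi_*(\psi\cdot\pi^*x)$ for
the universal curve $\pi:M_{g,1}\to M_g$.

\section{\bf Theorem 4}
\subsection{Modules}
Consider surfaces with parametrized boundary circles
$\partial_0,\ldots,\partial_r$. The circles
$\partial_1,\ldots,\partial_r$ are called {\em holes}. Define
complexes of rational chains, graded by genus,
$$\bN^r=\bigoplus_{g\geq0}C_*(\Gamma_{g,r+1}),\qquad\bR=\bN^0.$$
Boundary connected sum along $\partial_0$ makes $\bR$ an
$E_2$-algebra [GKR] and $\bN^r$ a left $\bR$-module. Projection to
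genus 0 makes $\Q$ an $\bR$-module. For a left module $\bN$ in
nonnegative genera, let $T_{g,d}(\bN)$ be the homology of the derived
tensor product $\Q\otimes_{\bR}\bN$ in genus $g$ and degree $d$. Let
$\mathcal{H}=T(\Q)$.

Left modules over an $E_2$-algebra form a monoidal category (see
[RW]). Let $\bR/\sigma$ and $\bR/\nu$ be the cones of multiplication
by $\sigma$ and $\nu$, and let
$$\bS=\bR/\nu\otimes_{\bR}\bR/\sigma.$$
In genus $g$, the complex $\bS$ is the cone of the map of Theorem 4.
We must prove $H_{g,d}(\bS)=0$ for $d<g$. Two results of [GKR] are
used, the connectivity of the $E_1$-splitting complex and the
rational secondary stability theorem:
\begin{equation}\label{gkr1}
\mathcal{H}_{g,d}=0\ \text{ for }d<g,
\end{equation}
\begin{equation}\label{gkr2}
H_{g,d}(\bS)=0\ \text{ for }5d<4g.
\end{equation}
The genus filtration of a module has trivial modules as quotients.
So (\ref{gkr1}) has the following consequence.
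\begin{enumerate}
\item[($*$)] If $H_{h,d}(\bN)=0$ whenever $h\leq g$ and $d<h+a$, then
$T_{g,d}(\bN)=0$ for $d<g+a$.
\end{enumerate}

There are four basic kinds of module maps.
\begin{enumerate}
\item[$\bullet$] The {\em cap} $c_i:\bN^r\to\bN^{r-1}$ glues a disc to
hole $i$.
\item[$\bullet$] The map $\iota_i:\bN^{r-1}\to\bN^r$ creates hole $i$
by boundary connected sum with an annulus on the right.
\item[$\bullet$] A {\em split} $\bN^{r-1}\to\bN^r$ glues a pair of
pants along one hole.
\item[$\bullet$] The {\em merge} $m_{ij}:\bN^r\to\bN^{r-1}$ glues a
pair of pants along holes $i$ and $j$. It raises the genus by 1.
\end{enumerate}
We have $c_i\iota_i=1$, and $c_j\iota_i=\iota_ic_j$ for $j\neq i$.

\subsection{Dehn twists}
Let $\alpha$ be the homology class of a nonseparating Dehn twist, and
let $\tau_i$ be the class of the twist about hole $i$. Let
$\tau_{ij}$ be the class of the twist about a curve which bounds a
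pair of pants with holes $i$ and $j$. The group $H_1(\Gamma_{g,r+1})$
vanishes for $g\geq2$ and has basis $\alpha,\tau_1,\ldots,\tau_r$ for
$g=1$ (see [Kor]). In genus 1, the lantern relation gives
$\tau_{ij}=\tau_i+\tau_j$. By the chain relation, the two boundary
twists of a 2-holed torus add up to $12\alpha$.

Let $U_g$ be $H_1(\Gamma_{g,r+1})$ modulo $\alpha$. The spectral
sequence
$$E^2_{s,t}=\Tor_s^{H_*(\bR)}\big(\Q,H_*(\bN^r)\big)_t
\ \Longrightarrow\ T_{*,s+t}(\bN^r)$$
is easily computed for $t\leq1$. The submodule of $H_*(\bN^r)$
generated by $H_0$ is a free summand of rank 1. The quotient begins
in degree 1 with $U=\bigoplus U_g$. Hence $E^2_{s,0}=0$ for $s>0$,
and $E^2_{1,1}=\Tor_1^{\Q[\sigma]}(\Q,U)$. The latter term survives.
We obtain surjections
$$\epsilon:T_{g,2}(\bN^r)\to\ker(\sigma:U_{g-1}\to U_g),$$
compatible with the four kinds of maps and with permutations of the
holes.

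For $g=2$, the target of $\epsilon$ is $U_1$, with basis
$\tau_1,\ldots,\tau_r$. For $g=1$, the target contains
$\tau_{ij}-\tau_i-\tau_j$. Choose a lift
$\omega_{ij}\in T_{1,2}(\bN^r)$ of this class.

\begin{pr}
Let $\tau_*$ be the twist about the hole created by $m_{kl}$. Then
$$\epsilon(m_{kl}\,\omega_{ij})=\begin{cases}
-\tau_*&\text{if }\{k,l\}=\{i,j\},\\
-\tau_j&\text{if }\{k,l\}\cap\{i,j\}=\{i\},\\
\ \ 0&\text{if }\{k,l\}\cap\{i,j\}=\emptyset.\end{cases}$$
\end{pr}

\bpf
We compute the image of $\tau_{ij}-\tau_i-\tau_j$ in genus 1, modulo
$\alpha$. In the first case, the curves of $\tau_i$ and $\tau_j$
become nonseparating. The curve of $\tau_{ij}$ and the new hole bound
a 2-holed torus, so the chain relation applies. In the second case,
the curves of $\tau_{ij}$ and $\tau_i$ become nonseparating. The
third case is the lantern relation.
\epf

\subsection{Arcs}

\begin{pr}
For $d\leq g$, the group $T_{g,d}(\bN^r)$ vanishes unless $(g,d)$ is
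$(0,0)$ or $(2,2)$. We have $T_{0,0}(\bN^r)=\Q$, and $\epsilon$
identifies $T_{2,2}(\bN^r)$ with $\bigoplus_{i=1}^r\Q\,\tau_i$.
\end{pr}

\bpf
Genus 0 is clear. We use induction on $g$ and then on $d$, for all
$r$ at once. Fix $g\geq1$ and $d\leq g$, and let
$a_r=\dim T_{g,d}(\bN^r)$. Note $a_0=0$.

\vspace{5pt}
\noindent{\em Step 1: the resolution.}
Let $r\geq2$, and choose a point on each of the holes 1 and 2.
Consider the complex whose simplices are the nonseparating systems of
arcs from the first point to the second. In genus $h$, it is
$(2h-1)$-connected ([H, Theorem 1.4]; see also [W, Section 4]). Its
equivariant chains form an $\bR$-module mapping to $\bN^r$. By
($*$) applied to the cone, this map is surjective on $T_{g,d}$.

Now collapse holes 1 and 2 to marked points, and let $\check{\bN}^r$
be the resulting module. The mapping class groups are divided by a
central $\Z^2$, so there is a spectral sequence
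$$T(\check{\bN}^r)\otimes H_*(\Z^2)\Longrightarrow T(\bN^r).$$
By induction, $T(\bN^r)$ vanishes in genus $g$ below degree $d$.
Hence $T_{g,d}(\bN^r)=T_{g,d}(\check{\bN}^r)$. Let $\mathbf{A}$ be
the module of equivariant chains on the complex of nonseparating arc
systems between the two marked points. The first complex maps to this
one. Therefore $T_{g,d}(\mathbf{A})\to T_{g,d}(\check{\bN}^r)$ is
surjective, and
$$a_r\leq\dim T_{g,d}(\mathbf{A}).$$

A system of $p$ arcs is a ribbon graph $G$ with two labelled
vertices, and $G$ determines the orbit of the system. If $G$ has
genus $h$, then $G$ has $p-2h$ boundary circles, and its complement
has genus $g-p+h+1$. The stabilizer is an extension of the finite
group $\operatorname{Aut}G$ by the mapping class group of the
complement. The skeletal filtration gives a spectral sequence
converging to $T_{g,*}(\mathbf{A})$, with
$$E^1_{p-1,q}=\bigoplus_G\Big(T_{g-p+h+1,\,q}(\bN^{p-2h+r-2})
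\otimes\operatorname{sgn}\Big)_{\operatorname{Aut}G}.$$
Here $\operatorname{sgn}$ is the sign of the action on the edges. The
differential $d^1$ is the signed sum over the deletions of an edge. A
deletion acts by a merge if the two sides of the edge lie on
different circles, and by a split otherwise.

The column $p=1$ contributes at most $a_{r-1}$ in total degree $d$.
For $p\geq2$, the complement has genus less than $g$, so the term of
$G$ vanishes below total degree $g+h$. Let $e_r$ be the total
dimension of $E^2$ in degree $d$ over the columns $p\geq2$. Then
\begin{equation}\label{ineq}
a_r\leq a_{r-1}+e_r,
\end{equation}
and $e_r=0$ if $d<g$.

\vspace{5pt}
\noindent{\em Step 2: the planar graphs.}
Let $d=g$. Only $h=0$ contributes. There is a unique such graph $G_p$
with $p$ edges. Its $p$ circles are cyclically ordered, and
$\operatorname{Aut}G_p=\Z/p$ rotates them. By induction, the
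complement must have genus 0 or 2, so $p=g+1$ or $p=g-1$. In the
first case, the term is spanned by the point class. In the second, it
is spanned by the classes $\tau_k$, where $k$ is a circle of $G_p$ or
one of the $r-2$ remaining holes.

Suppose $p\geq4$, and take one of these generators. Choose two
non-adjacent circles $i$ and $j$ of $G_p$, both different from $k$ if
the generator is $\tau_k$. Add an edge from the corner of circle $i$
at the first vertex to the corner of circle $j$ at the second. The
new graph has genus 1. Deletion of the new edge acts by the split
which creates circles $i$ and $j$, and the generator lies in the
image of this split. Since $i$ and $j$ are not adjacent, deletion of
any other edge leaves a graph of genus 1, whose term vanishes in
total degree $g$. So the generator is a $d^1$-boundary. The columns
$p\geq4$ do not contribute to $e_r$.

Suppose $p=g-1$ is 2 or 3. In the coinvariants, the classes $\tau_k$
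of the circles of $G_p$ are all equal to $\pm v$ for a single element
$v$. Consider $\omega_{ij}$ in the term of $G_{p+1}$, for adjacent
circles $i$ and $j$. Exactly three edges of $G_{p+1}$ border circle
$i$ or circle $j$. By Proposition 8, each of these three deletions
contributes $\pm v$ to $d^1\omega_{ij}$, and any other deletion
contributes 0. An odd multiple of $v$ is thus a boundary, and $v=0$
in $E^2$. Only the classes of the remaining holes are left. Hence
$$e_r\leq r-2\quad\text{for }g\geq3.$$

For $g=1$, the only generator is the point class for $p=2$. It
vanishes in the coinvariants, since the rotation exchanges the two
edges. So $e_r=0$. For $g=2$, the only generator is the point class
for $p=3$. So $e_r\leq1$.

\vspace{5pt}
\noindent{\em Step 3: counting.}
Suppose some $a_r$ is nonzero, and let $s\geq1$ be the least such
index. On $T_{g,d}(\bN^s)$, we have $c_i\iota_i=1$ and
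$c_j\iota_i=\iota_ic_j=0$ for $j\neq i$. The images of
$\iota_1,\ldots,\iota_{s+1}$ are therefore independent, and
$a_{s+1}\geq(s+1)a_s$. By (\ref{ineq}),
$$s\,a_s\leq e_{s+1}.$$
Unless $(g,d)=(2,2)$, we have shown $e_{s+1}\leq s-1$. This is a
contradiction.

If $(g,d)=(2,2)$, the surjectivity of $\epsilon$ gives $a_r\geq r$.
Then $s=1$ and $a_1\leq e_2\leq1$. By (\ref{ineq}), $a_r\leq r$ for
all $r$. So $\epsilon$ is an isomorphism.
\epf

\subsection{Curves}

\begin{pr}
$\mathcal{H}_{g,g}=0$ for $g\geq5$.
\end{pr}

\bpf
The complex of nonseparating systems of simple closed curves on a
genus $g$ surface with one boundary circle is $(g-2)$-connected [H,
Theorem 1.1]. Let $\bK$ be the cone of the map from its equivariant
chains to $\bR$. Then $H_{g,d}(\bK)=0$ for $d<g$, and the genus 0
part of $\bK$ is $\Q$. By ($*$) applied to the fiber of $\bK\to\Q$,
the map $T_{g,g}(\bK)\to\mathcal{H}_{g,g}$ is surjective.

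Filter $\bK$ by the number $p$ of curves. The term $p=0$ is $\bR$ and
contributes nothing in positive genus. The subgroup fixing each of
$p$ oriented curves is the quotient of $\Gamma_{g-p,2p+1}$ by a
central $\Z^p$. As in Step 1, this quotient does not change $T$ in
the lowest degree. So the contribution to $T_{g,g}(\bK)$ is a
quotient of
$$\big(T_{g-p,g-p}(\bN^{2p})\otimes\operatorname{sgn}\big)
_{\mathbb{S}_p},$$
where $\mathbb{S}_p$ permutes the $p$ pairs of holes. By Proposition
9, we may assume $p=g$ or $p=g-2$, so $p\geq3$. The point class and
each class $\tau_i$ are then fixed by some transposition. The
coinvariants vanish.
\epf

\subsection{The stability Hopf algebra}
As $\bR$ is an $E_2$-algebra, $\mathcal{H}$ is a connected Hopf
algebra, and $T$ is a monoidal functor to left
$\mathcal{H}$-comodules. By (\ref{gkr1}), the diagonal
$$\Delta=\bigoplus_g\mathcal{H}_{g,g}$$
is a Hopf subalgebra. It is the stability Hopf algebra of [RW]. The
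following is a case of the principle of [RW] that $\Delta$ controls
stability.

\begin{pr}
If a map of modules $\bN\to\Q$ induces an isomorphism
$T(\bN)\cong\Delta$, then $H_{g,d}(\bN)=0$ for $d<g$.
\end{pr}

\bpf
Bar--cobar duality gives a spectral sequence
$$\Cotor^s_{\mathcal{H}}\big(\Q,T(\bN)\big)_{g,t}
\ \Longrightarrow\ H_{g,t-s}(\bN).$$
It converges since $s\leq g$ in genus $g$. Let
$\overline{\mathcal{H}}=\Q\otimes_\Delta\mathcal{H}$. By [MM, Theorem
4.4], $\mathcal{H}\cong\Delta\otimes\overline{\mathcal{H}}$ as a left
$\Delta$-module and a right $\overline{\mathcal{H}}$-comodule. Change
of rings then gives
$$\Cotor_{\mathcal{H}}(\Q,\Delta)=
\Cotor_{\overline{\mathcal{H}}}(\Q,\Q).$$
In positive genus, $\overline{\mathcal{H}}_{g,t}$ vanishes for
$t\leq g$. So $\Cotor^s$ is concentrated in the range $t\geq g+s$.
\epf

The space $T(\bS)$ has a basis of four elements, of bidegrees
$(0,0)$, $(1,1)$, $(3,3)$, and $(4,4)$. The map $\bS\to\Q$ sends
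them, up to sign, to
$$1,\quad\overline{\sigma},\quad\overline{\nu},\quad
\overline{\nu}\,\overline{\sigma}\ \in\Delta,$$
where $\overline{\sigma}$ and $\overline{\nu}$ are the primitive
classes obtained by suspending $\sigma$ and $\nu$. These four
elements span $\Delta$. In genus at least 5, this is Proposition 10.
In genus $g\leq4$, (\ref{gkr2}) gives $H_{g,d}(\bS)=0$ for $d<g$, and
the claim follows from ($*$) applied to the fiber of $\bS\to\Q$.

The class $\overline{\sigma}$ is nonzero, since
$\mathcal{H}_{1,1}=H_0(\Gamma_{1,1})$. If $\overline{\nu}$ were zero,
Proposition 11 would apply to $\bR/\sigma$ and give
$H_2(\Gamma_{3,1},\Gamma_{2,1})=0$. This is false, because
$\lambda_1$ vanishes in genus 2 and detects $\nu$. So
$\overline{\nu}\neq0$. The reduced coproduct of
$\overline{\nu}\,\overline{\sigma}$ is
$\overline{\nu}\otimes\overline{\sigma}-
\overline{\sigma}\otimes\overline{\nu}$, which is also nonzero. Hence
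$T(\bS)\cong\Delta$. By Proposition 11, $H_{g,d}(\bS)=0$ for $d<g$.
This proves Theorem 4, and with it Theorems 1--3.

\end{document}
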